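\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\Gs}{\mathsf{G}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\gf}{\mathfrak{g}}

\title[Borel Anosov representations in dimension seven]{Restrictions on Borel Anosov representations and their failure in dimension seven}
\author{Claude}
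\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a Borel Anosov subgroup of $\SL_7(\Rb)$ isomorphic to the free product of a closed surface group with $\Zb$. This answers a question of Sambarino in the negative, in the smallest possible dimension. The example lies in the split real form of $\Gs_2$.

We also show that when $d\not\equiv 0,\pm1 \pmod 8$, a group with a relatively Borel Anosov representation into $\SL_d(\Rb)$ is virtually a free group or a surface group.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the groups that admit Borel Anosov, or relatively Borel Anosov, representations into $\SL_d(\Rb)$. Anosov representations \cite{Lab,GW} extend convex cocompactness to higher rank, and relatively Anosov representations (see \cite{ZZ}) do the same for geometric finiteness. The Borel condition, which asks for the $k$-Anosov property for every $k$, is the most restrictive of these conditions. Free groups and surface groups have Borel Anosov representations in every dimension; throughout, a \emph{surface group} is the fundamental group of a closed hyperbolic surface. Sambarino asked whether, up to finite index, there are any other examples.

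The results so far have all been positive. Canary--Tsouvalas \cite{CT} treated $d=3,4$, Tsouvalas \cite{Tso} treated $d\equiv2\pmod 4$, and Dey \cite{Dey} treated $d\equiv 2,\dots,6\pmod 8$ (with $d\neq5$ in the published version; see also \cite{ER}). The same conclusion holds in $\Sp_{2m}(\Rb)$ \cite{DGR}. For $d\equiv0,\pm1\pmod8$, Evans--Riestenberg \cite{ER} found transverse spheres of dimension at least $3$ in the full flag manifold. Transversality alone therefore cannot settle these cases, and they have remained open.

In the relative setting, Tsouvalas--Zhu \cite[Thm.\ 1.1]{TZ} proved that a group with a relatively Anosov representation into $\SL_3(\Rb)$ is virtually a free group or a surface group. They also proved that a group with a relatively $(2q+1)$-Anosov representation into $\SL_{4q+2}(\Rb)$ is virtually a surface group or a free product of nilpotent groups \cite[Cor.\ 1.3]{TZ}.

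Our main result is that such restrictions fail in dimension seven. Let $\Gs<\SL_7(\Rb)$ be the split real form of $\Gs_2$.

\begin{theorem}\label{thm:main}
For all $r\geq1$ and $s\geq0$, there is a subgroup of $\Gs$ which is Borel Anosov in $\SL_7(\Rb)$ and is isomorphic to a free product of $r$ surface groups and $s$ infinite cyclic groups.
\end{theorem}

If $r+s\geq2$, such a group has infinitely many ends and contains a surface group. Hence it is not virtually free, not virtually a surface group, and not virtually a free product of nilpotent groups. Sambarino's question thus has a negative answer.

Theorem \ref{thm:main} follows, by a known combination theorem, from a statement about surface groups.

\begin{theorem}\label{thm:surface}
Let $\Sigma<\SO_0(2,1)$ be a torsion-free uniform lattice, and let $\rho_0$ be the inclusion $\Sigma<\SO_0(2,1)<\SU(2,1)<\Gs$. There are representations $\rho_t\colon\Sigma\to\Gs$, converging to $\rho_0$ as $t\to0$, such that for all small $t>0$:
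\begin{enumerate}
\item $\rho_t$ is Borel Anosov, in $\Gs$ and in $\SL_7(\Rb)$;
\item some full flag of $\Gs$ is transverse to every flag in the limit set of $\rho_t$.
\end{enumerate}
\end{theorem}

In the other direction, we extend \cite[Thm.\ 1.1]{TZ} from $d=3$ to five of the eight residues modulo $8$.

\begin{theorem}\label{thm:relative}
Suppose that $d\not\equiv0,\pm1\pmod8$ and that $\rho\colon(\Gamma,\Pc)\to\SL_d(\Rb)$ is relatively Borel Anosov. Then $\Gamma$ is virtually a free group or a surface group.
\end{theorem}

So $7$ is exactly the first dimension in which the restriction fails, with or without peripheral subgroups. We do not settle the dimensions $d\geq8$ with $d\equiv0,\pm1\pmod 8$.

The representation $\rho_0$ is not Borel Anosov, because its largest eigenvalue is double. We deform it so that the two top eigenlines separate. The first-order term of the deformation has no definite sign along the geodesic flow, and it is much larger than the second-order term. In a suitable basis, however, the first-order term is diagonal and the second-order term has positive off-diagonal entries. A positive cone is therefore preserved. This cone is wide, and the natural candidate for a transverse flag lies exactly on the borderline. We correct the candidate by an extension argument of Kirszbraun type (compare \cite{Val}).

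The closest precedent for the first step is the work of Yao--Zhang \cite{YZ}. They use a positive second variation at the Barbot representation, where the first variation vanishes, to obtain non-Hitchin Borel Anosov surface groups in $\SL_{3k}(\Rb)$. Our second-order computation is a matrix version of Wolf's formula for the Hessian of length \cite{Wolf}. The candidate flag comes from the transverse $3$-spheres of \cite{ER}.

\section{Preliminaries}

\subsection{Anosov representations}\label{sec:anosov}
Write $\mu_1(g)\geq\dots\geq\mu_d(g)$ for the logarithms of the singular values of $g\in\SL_d(\Rb)$. A representation $\rho$ of a finitely generated group is \emph{$k$-Anosov} if $(\mu_k-\mu_{k+1})(\rho(\gamma))$ grows at least linearly in the word length of $\gamma$ \cite{KLP,BPS}. The group is then hyperbolic, $\ker\rho$ is finite, and there are continuous equivariant limit maps $\xi^k,\xi^{d-k}$. These are transverse at distinct points of the boundary. A representation into a semisimple group is \emph{Borel Anosov} if every simple root of its Cartan projection grows at least linearly.

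We use three standard facts.

\smallskip
\noindent(A) Let $S$ be a closed hyperbolic surface and take a flat bundle over $S$. Suppose that parallel transport along the geodesic flow has a dominated splitting whose dominating summand $E$ has rank $k$. Then the holonomy is $k$-Anosov. Moreover, at a unit tangent vector with backward endpoint $x$, the fibre of $E$ is $\xi^k(x)$ \cite{Lab,BPS}.

\smallskip
\noindent(B) Suppose that the time-one map of a linear flow over a compact base sends a continuous field of closed cones of index $k$ strictly into itself. Then the flow has a dominated splitting whose dominating summand has rank $k$ and lies in the cones \cite{CP}.

\smallskip
\noindent(C) Let $\Gamma_1,\dots,\Gamma_m$ be Borel Anosov subgroups of a linear semisimple group. Suppose that for $j\neq k$, every limit flag of $\Gamma_j$ is transverse to every limit flag of $\Gamma_k$. Then there are finite-index subgroups $\Gamma_j'<\Gamma_j$ that generate a Borel Anosov subgroup isomorphic to $\Gamma_1'*\dots*\Gamma_m'$ \cite{DKL}.

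\subsection{Relatively Anosov representations}\label{sec:rel}
Relatively hyperbolic groups $(\Gamma,\Pc)$ are taken to be finitely generated and non-elementary. We call $\rho\colon(\Gamma,\Pc)\to\SL_d(\Rb)$ \emph{relatively Borel Anosov} if it is relatively $k$-Anosov, in the sense of \cite{ZZ,TZ}, for every $k\leq d/2$. We need only the following consequences (see \cite{ZZ} and \cite[\S2]{TZ}).

The kernel of $\rho$ is finite and its image is discrete. There is a continuous equivariant map $\xi$ from the Bowditch boundary $\partial(\Gamma,\Pc)$ to the manifold of full flags, and it sends distinct points to transverse flags. Each $P\in\Pc$ is finitely generated and virtually nilpotent, and all eigenvalues of elements of $\rho(P)$ have modulus one.

\subsection{The group $\Gs$}\label{sec:G2}
Let $V=\Rb^{2,1}$, with orthonormal basis $e_0,e_1,e_2$ and $\langle e_0,e_0\rangle=-1$. Define a cross product by $\langle v\times v',v''\rangle=\det(v,v',v'')$. Then
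\[
e_0\times e_1=e_2,\qquad e_1\times e_2=-e_0,\qquad e_2\times e_0=e_1,
\]
\begin{equation}\label{eq:triple}
v\times(v'\times v'')=\langle v,v'\rangle v''-\langle v,v''\rangle v',
\end{equation}
and $v\mapsto v\times\cdot$ identifies $(V,\times)$ with $\mathfrak{so}(V)$.

Let $W=V\oplus V\oplus\Rb$. We write its elements as $(a,b,r)$, and identify $V\oplus V$ with $V\otimes\Cb=\Cb^{2,1}$ by $(a,b)\mapsto a+ib$. Give $W$ the form $\langle a,a'\rangle+\langle b,b'\rangle-rr'$, of signature $(4,3)$.

Regard $a,b$ as $V$-valued $1$-forms on $W$, and $r$ as a scalar $1$-form. For $V$-valued forms, put
\[
[\alpha,\beta,\gamma]=\sum\epsilon_{jkl}\,\alpha^j\wedge\beta^k\wedge\gamma^l,\qquad
\langle\alpha\wedge\beta\rangle=\sum\langle e_j,e_k\rangle\,\alpha^j\wedge\beta^k .
\]
The split group $\Gs$ is the stabilizer of the $3$-form
\[
\varphi=\operatorname{Re}{\det}_{\Cb}+r\wedge\langle a\wedge b\rangle=\tfrac16[a,a,a]-\tfrac12[a,b,b]+r\wedge\langle a\wedge b\rangle
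\]
(see \cite{Bry}). It preserves the bilinear form on $W$, and it visibly contains $\SU(2,1)$ and hence $\SO_0(V)$. Let $\gf$ be its Lie algebra. For $v\in V$, define endomorphisms of $W$ by
\begin{align*}
H(v)(a,b,r)&=(v\times a,\ v\times b,\ 0),\\
X(v)(a,b,r)&=(v\times b+2rv,\ v\times a,\ 2\langle v,a\rangle),\\
Y(v)(a,b,r)&=(5\,v\times a,\ v\times b+4rv,\ 4\langle v,b\rangle).
\end{align*}
These three maps are $\SO_0(V)$-equivariant, and $H(V)=\mathfrak{so}(V)$.

\begin{lemma}\label{lem:algebra}
We have $[X(v),X(v')]=Y(v\times v')$ and $X(v),Y(v)\in\gf$. No non-zero element of $\gf$ commutes with $H(V)$.
\end{lemma}
\begin{proof}
The endomorphism $X(v)X(v')$ sends $(a,b,r)$ to
\[
\big(v\times(v'\times a)+4\langle v',a\rangle v,\ \ v\times(v'\times b)+2r\,v\times v',\ \ 2\det(v,v',b)+4r\langle v,v'\rangle\big).
\]
Antisymmetrizing and using \eqref{eq:triple} gives the bracket formula.

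Next, differentiate $\varphi$ along $X(v)$. The terms containing $r$ add up to
\[
r\wedge\big([v,a,a]-[v,b,b]\big)+r\wedge\big([v,b,b]-[v,a,a]\big)=0 .
\]
The other terms are
\[
\tfrac12[v\times b,a,a]-\tfrac12[v\times b,b,b]-[a,b,v\times a]+2\langle v,a\rangle\wedge\langle a\wedge b\rangle .
\]
Invariance of $\det$ gives $[v\times b,b,b]=0$ and $[v\times b,a,a]=-2[a,b,v\times a]$. Also, \eqref{eq:triple} gives $[v\times b,a,a]=-2\langle v,a\rangle\wedge\langle a\wedge b\rangle$. So these terms cancel too, and $X(v)\in\gf$. The bracket formula then gives $Y(v)\in\gf$.

Finally, the centralizer of $H(V)$ in $\mathfrak{so}(W)$ is spanned by multiplication by $i$ on $V\otimes\Cb$. This endomorphism does not annihilate $\varphi$.
\end{proof}

Put $n=e_0+e_1$. The eigenspaces of $H(e_2)$, indexed by their eigenvalues, are
\[
W_1=\Cb n,\qquad W_0=\Cb e_2\oplus\Rb,\qquad W_{-1}=\Cb(e_0-e_1).
\]
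The maps $X(e_2)$ and $Y(e_2)$ preserve each $W_j$. The maps $X(e_1)$ and $Y(e_0)$ send $W_j$ into $W_{j-1}\oplus W_{j+1}$. Use the coordinates $(y_1,y_2)\mapsto(y_1+iy_2)n$ on $W_1$, and let $\pi$ be the projection to $W_1$ along $W_0\oplus W_{-1}$. Then
\begin{equation}\label{eq:blocks}
X(e_2)|_{W_1}=\sigma:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
Y(e_2)|_{W_1}=D:=\begin{pmatrix}5&0\\0&1\end{pmatrix},\quad
\pi X(e_1)^2|_{W_1}=\tfrac12D.
\end{equation}
For the last equality, note that $X(e_1)$ acts by
\[
(y_1n,y_2n,0)\mapsto(-y_2e_2,-y_1e_2,2y_1)\mapsto(y_1e_0+4y_1e_1,\ y_2e_0,\ 0).
\]

We give $W$ the Euclidean product $w\cdot w'$ in which the evident basis is orthonormal. Elements of $\Gs$ satisfy $\mu_{8-k}=-\mu_k$ and $\mu_1=\mu_2+\mu_3$. Each of the six gaps $\mu_k-\mu_{k+1}$ therefore equals one of the two simple roots $\mu_1-\mu_2$ and $\mu_2-\mu_3$. It follows that for a representation into $\Gs$ the following are equivalent: being $1$- and $2$-Anosov, being Borel Anosov in $\Gs$, and being Borel Anosov in $\SL_7(\Rb)$.

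For small $\epsilon>0$, the element $H(e_2)+\epsilon Y(e_2)$ has the distinct eigenvalues $\pm(1+5\epsilon),\pm(1+\epsilon),\pm4\epsilon,0$. Its attracting line is $\Rb n$ and its attracting plane is $\Cb n$. So the full flag manifold $\Fc$ of $\Gs$ is the orbit of the pair $(\Rb n,\Cb n)$.

Two flags in $\Fc$ are transverse if and only if the bilinear form pairs their lines non-degenerately and pairs their planes non-degenerately. The group $\Gs$ is transitive on null lines, so the projection from $\Fc$ to the space of null lines is open.

\section{Proofs of Theorem \ref{thm:surface} and Theorem \ref{thm:main}}

Let $\Hb^2\subset V$ be the hyperboloid through $e_0$, and let $S=\Sigma\backslash\Hb^2$. Write $x$ for the position vector, and $J\zeta=x\times\zeta$ for the complex structure on $T\Hb^2$. All $O(\cdot)$ terms below are uniform on $S$ or on $T^1S$.

\subsection{The deformation}
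Fix a non-zero holomorphic quadratic differential on $S$. Its real part defines a traceless symmetric endomorphism $T$ of the tangent bundle that satisfies the Codazzi equation $d^\nabla T=0$. Let $u$ be the solution on $S$ of
\[
2u-\Delta u=-\det T .
\]
The right side is non-negative and not identically zero. Hence $u>0$, by the strong maximum principle. Define $\Sigma$-equivariant $V$-valued $1$-forms on $\Hb^2$ by
\[
\alpha(\zeta)=T\zeta,\qquad \beta(\zeta)=-u\,J\zeta+du(J\zeta)\,x .
\]

\begin{lemma}\label{lem:forms}
We have $d\alpha=0$ and $d\beta(\zeta,\zeta')=\alpha(\zeta)\times\alpha(\zeta')$.
\end{lemma}
\begin{proof}
The tangential part of $d\alpha$ is $d^\nabla T=0$. The normal part vanishes because $T$ is symmetric.

Evaluate the remaining forms on an oriented orthonormal pair $\zeta,\zeta'$, for which $\zeta\times\zeta'=-x$. The derivative of $uJ=u\,x\times dx$ takes the value $-\nabla u-2ux$. The derivative of $(du\circ J)\,x$ takes the value $-\nabla u-(\Delta u)x$. Thus
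\[
d\beta(\zeta,\zeta')=(2u-\Delta u)x=-(\det T)\,x=T\zeta\times T\zeta'.\qedhere
\]
\end{proof}

Let $A$ be a $\rho_0$-equivariant $\gf$-valued $1$-form on $\Hb^2$. It defines a connection $d-A$ on the bundle $\Sigma\backslash(\Hb^2\times W)$. This connection is flat exactly when the $2$-form
\[
R(A)(\zeta,\zeta')=dA(\zeta,\zeta')-[A(\zeta),A(\zeta')]
\]
vanishes.

\begin{proposition}\label{prop:flat}
For small $t$, there are equivariant $\gf$-valued $1$-forms $A_t$ of class $C^1$ with $R(A_t)=0$ and
\[
A_t=tX(\alpha)+t^2Y(\beta)+O(t^3).
\]
\end{proposition}
\begin{proof}
Let $A_t^0=tX(\alpha)+t^2Y(\beta)$. By Lemmas \ref{lem:algebra} and \ref{lem:forms}, $R(A_t^0)=O(t^3)$.

Since $\Sigma$ is Zariski dense in $\SO_0(V)$, Lemma \ref{lem:algebra} gives $H^0(S;\gf)=0$. By Poincar\'e duality, $H^2(S;\gf)=0$. Hodge theory then gives a bounded right inverse $Q$ of $d$, from $2$-forms of class $C^{0,1/2}$ to $1$-forms of class $C^{1,1/2}$.

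The map $(t,\psi)\mapsto R(A_t^0+Q\psi)$ is smooth, and its $\psi$-derivative at $(0,0)$ is the identity. The implicit function theorem gives zeros $\psi_t=O(t^3)$. Set $A_t=A_t^0+Q\psi_t$.
\end{proof}

Let $\rho_t\colon\Sigma\to\Gs$ be the holonomy of $d-A_t$, based at $e_0$. Then $\rho_t\to\rho_0$ as $t\to0$.

\subsection{The Anosov property}
We parametrize $\partial\Hb^2$ by the null vectors $n_\theta=e_0+\cos\theta\,e_1+\sin\theta\,e_2$.

\begin{proposition}\label{prop:anosov}
For small $t>0$, the representation $\rho_t$ is $1$-Anosov and $2$-Anosov. Its limit maps satisfy the following, uniformly in $\theta$. The plane $\xi_t^2(\theta)$ is within $O(t)$ of $\Cb n_\theta$. The line $\xi^1_t(\theta)$ is spanned by a vector
\[
e^{i\phi}n_\theta+O(t),\qquad\text{where }\phi=\phi_t(\theta)\in[-\pi/4,\pi/4].
\]
\end{proposition}

\begin{proof}
{\bf We first write down the equation of parallel transport.} Let $c(\tau)$ be a unit speed geodesic. Let $g(\tau)\in\SO_0(V)$ send $e_0$ to $c(\tau)$ and $e_1$ to $-\dot c(\tau)$. Then $g(\tau)=g(0)\exp(-\tau H(e_2))$, and the backward endpoint of $c$ is spanned by $g(0)n$. We may write
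\[
\alpha(\dot c)=g(\kappa e_2+\lambda e_1),\qquad\beta(\dot c)=g(ue_2+\nu e_0),
\]
where $\kappa,\lambda,\nu$ are smooth functions on $T^1S$. A section $g(\tau)w(\tau)$ is parallel if and only if $\dot w=Mw$, where
\[
M=H(e_2)+tX(\kappa e_2+\lambda e_1)+t^2Y(ue_2+\nu e_0)+O(t^3).
\]
This defines a linear flow on $T^1S\times W$.

{\bf We next find a dominating plane field.} Put $W'=W_0\oplus W_{-1}$. When $t=0$, every cone $\{w_1+w'\in W_1\oplus W':|w'|\leq\epsilon|w_1|\}$ is strictly invariant. So by (B), for small $t$ there is a dominated splitting $E\oplus E'$ in which $E$ is the graph of a continuous map $Z\colon T^1S\to\operatorname{Hom}(W_1,W')$. Moreover $Z\to0$ uniformly as $t\to0$.

Write $M$ in blocks with respect to $W_1\oplus W'$. Invariance of $E$ says that along each orbit
\begin{align*}
\dot Z&=M_{21}+M_{22}Z-ZM_{11}-ZM_{12}Z\\
&=(H(e_2)-1)Z+t\lambda X(e_1)|_{W_1}+O(t|Z|+t^2).
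\end{align*}
The eigenvalues of $H(e_2)-1$ on $W'$ are $-1$ and $-2$, and $Z$ is bounded. Variation of constants from $\tau=-\infty$ therefore gives $Z=O(t)$. Since $X(e_1)W_1\subset W_0$, applying it a second time gives
\[
Z=t\eta\,X(e_1)|_{W_1}+O(t^2),\qquad\text{where }\eta(\tau)=\int_{-\infty}^\tau e^{s-\tau}\lambda(s)\,ds .
\]
Note that $\eta$ is a continuous function on $T^1S$, and that $\dot\eta=\lambda-\eta$.

{\bf We now split the plane field.} Let $y\in W_1\cong\Rb^2$ be the projection of a solution that lies in $E$. It satisfies $\dot y=(M_{11}+M_{12}Z)y$. By \eqref{eq:blocks}, this reads
\[
\dot y=\Big(1+t\kappa\sigma+t^2\big(u+\tfrac12\lambda\eta\big)D+O(t^3)\Big)y .
\]
We have $\lambda\eta=\eta^2+\frac12\frac{d}{d\tau}\eta^2$. Substituting $y=\exp(\frac14t^2\eta^2D)\,\tilde y$ therefore gives
\[
\dot{\tilde y}=\big(1+t\kappa\sigma+t^2hD+O(t^3)\big)\tilde y,\qquad h=u+\tfrac12\eta^2\geq\min u>0 .
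\]
In the coordinates $\tilde y_1+\tilde y_2$ and $\tilde y_1-\tilde y_2$, the matrix of this system is
\[
\begin{pmatrix}1+t\kappa+3t^2h&2t^2h\\ 2t^2h&1-t\kappa+3t^2h\end{pmatrix}+O(t^3).
\]
For small $t>0$, both off-diagonal entries are positive at every point of $T^1S$. The time-one map then has positive entries, whatever the values of $\kappa$. So it sends the cone $\{|\tilde y_2|\leq|\tilde y_1|\}$ strictly into itself.

By (B), there is a dominated splitting $E=L\oplus L'$ with $L$ in this cone. Since $E$ dominates $E'$, the line $L$ dominates $L'\oplus E'$. By (A), $\rho_t$ is $1$-Anosov and $2$-Anosov.

To locate the limit maps, take $g(0)$ to be the rotation by $\theta$ that fixes $e_0$. Then $\xi^1_t(\theta)=g(0)L$ and $\xi^2_t(\theta)=g(0)E$. The estimates follow from $Z=O(t)$ and $y=\tilde y+O(t^2|\tilde y|)$.
\end{proof}

In view of \S\ref{sec:G2}, this proves part (1) of Theorem \ref{thm:surface}.

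\subsection{A transverse flag}
We begin with a localized form of Kirszbraun's extension argument.

\begin{lemma}\label{lem:extension}
Let $K$ be a compact set of pairs $(p,q)$, where $p$ and $q$ are unit vectors in two Euclidean spaces. Suppose that $p\cdot p'<q\cdot q'$ whenever $(p,q)$ and $(p',q')$ are distinct points of $K$. Let $p_*$ and $q_0$ be unit vectors and let $0<\delta<\pi/3$. Suppose that every $(p,q)\in K$ satisfies
\[
p\neq p_*,\qquad q_0\cdot q\geq\tfrac12,\qquad p_*\cdot p<q_0\cdot q+\tfrac12(1-\cos\delta).
\]
Then there is a unit vector $q_*$, at angle at most $\delta$ from $q_0$, such that $p_*\cdot p<q_*\cdot q$ for all $(p,q)\in K$.
\end{lemma}
\begin{proof}
Let $C=\{k:|k|\leq1,\ k\cdot q_0\geq\cos\delta\}$. We claim that for each $(\bar p,\bar q)$ in the convex hull of $K$, some $k\in C$ satisfies $k\cdot\bar q>p_*\cdot\bar p$.

Write $(\bar p,\bar q)$ as a convex combination of distinct points of $K$ with positive weights. If there are at least two points, expanding the squares gives $|\bar p|^2<|\bar q|^2$. If there is only one, then $p_*\cdot\bar p<1=|\bar q|$. In both cases $p_*\cdot\bar p<|\bar q|$.

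Let $\vartheta$ be the angle between $\bar q$ and $q_0$. Since $q_0\cdot\bar q\geq\frac12$, we have $|\bar q|\geq\frac12$ and $\vartheta\leq\pi/3$. If $\vartheta\leq\delta$, take $k=\bar q/|\bar q|$. Otherwise, let $k$ be obtained by rotating $q_0$ through the angle $\delta$ towards $\bar q$. Then
\[
k\cdot\bar q-q_0\cdot\bar q=2|\bar q|\sin\big(\vartheta-\tfrac\delta2\big)\sin\tfrac\delta2\geq\tfrac12(1-\cos\delta),
\]
and the last hypothesis gives $k\cdot\bar q>p_*\cdot\bar p$. This proves the claim.

Both $C$ and the convex hull of $K$ are compact and convex, and $k\cdot\bar q-p_*\cdot\bar p$ is affine in each variable. By the minimax theorem, a single $k\in C$ works for all points of $K$. Take $q_*=k+sq_0$, with $s\geq0$ chosen so that $|q_*|=1$. This vector lies in $C$, and $q_*\cdot q\geq k\cdot q$ on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}(2)]
Let $n_*=e_0+ie_1$. The pair $F_0=(\Rb n_*,\Cb n_*)$ belongs to $\Fc$, since it is the image of $(\Rb n,\Cb n)$ under $\operatorname{diag}(1,i,-i)\in\SU(2,1)$.

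{\bf We first treat the planes.} The Hermitian product of $n_\theta$ and $n_*$ is $-1-i\cos\theta$, which never vanishes. So the real bilinear form pairs $\Cb n_\theta$ and $\Cb n_*$ non-degenerately for every $\theta$. By compactness and Proposition \ref{prop:anosov}, there is a neighbourhood $U\subset\Fc$ of $F_0$ with the following property: for all small $t>0$ and all $\theta$, the plane of every flag in $U$ pairs non-degenerately with $\xi_t^2(\theta)$.

Split $W=W^+\oplus W^-$, where $W^+=\Cb e_1\oplus\Cb e_2$ and $W^-=\Cb e_0\oplus\Rb$. In this splitting the bilinear form is $\langle p+q,p'+q'\rangle=p\cdot p'-q\cdot q'$. Put $p_*=ie_1$. The projection of $U$ to the space of null lines is open. So we may fix $\delta\in(0,\pi/3)$, independent of $t$, such that $\Rb(p_*+q)$ is the line of a flag in $U$ for every unit vector $q\in W^-$ at angle at most $\delta$ from $e_0$.

{\bf We now treat the lines.} For small $t>0$, Proposition \ref{prop:anosov} shows that the null line $\xi^1_t(\theta)$ has a unique generator $p(\theta)+q(\theta)$ with $|p|=|q|=1$ and $e_0\cdot q>0$. This generator is continuous in $\theta$, and
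\[
p(\theta)=e^{i\phi}(\cos\theta\,e_1+\sin\theta\,e_2)+O(t),\qquad q(\theta)=e^{i\phi}e_0+O(t),\qquad|\phi|\leq\pi/4 .
\]

By transversality of the limit maps, the function
\[
p(\theta)\cdot p(\theta')-q(\theta)\cdot q(\theta')
\]
does not vanish on the set of pairs of distinct points of the circle. That set is connected, so the function has constant sign. Among the three points $0,2\pi/3,4\pi/3$, there are two whose angles $\phi,\phi'$ differ by at most $\pi/4$. At this pair the function equals $-\frac32\cos(\phi-\phi')+O(t)<0$. Hence it is negative everywhere.

Since $|\phi|\leq\pi/4$, we also have
\[
p_*\cdot p(\theta)=\sin\phi\cos\theta+O(t)\leq\cos\phi+O(t)=e_0\cdot q(\theta)+O(t).
\]
For small $t$, moreover, $p(\theta)\neq p_*$ and $e_0\cdot q(\theta)\geq\frac12$. So for small $t>0$, Lemma \ref{lem:extension} applies to $K=\{(p(\theta),q(\theta))\}$ with $q_0=e_0$.

The lemma gives a null vector $p_*+q_*$ that pairs non-trivially with every line $\xi_t^1(\theta)$. By the choice of $\delta$, this vector spans the line of a flag in $U$. That flag is transverse to $(\xi^1_t(\theta),\xi^2_t(\theta))$ for every $\theta$.
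\end{proof}

\subsection{Free products}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a representation $\rho_t$ as in Theorem \ref{thm:surface}. It is faithful, since its kernel is finite and $\Sigma$ is torsion-free. Let $\Lambda\subset\Fc$ be its limit set.

The flags transverse to all of $\Lambda$ form a non-empty open set. Choose pairwise transverse flags $x_0,x_1,\dots,x_r$ and $y_1^\pm,\dots,y_s^\pm$ in this set. Let $g_j\in\Gs$ be loxodromic with attracting flag $x_j$ and repelling flag $x_0$. Let $h_k\in\Gs$ be loxodromic with attracting flag $y_k^+$ and repelling flag $y_k^-$.

As $N\to\infty$, the set $g_j^N\Lambda$ converges to $x_j$. So for large $N$, the groups $g_j^N\rho_t(\Sigma)g_j^{-N}$ and $\langle h_k\rangle$ have pairwise transverse limit sets. By (C), finite-index subgroups of them generate their free product, and this product is Borel Anosov in $\Gs$. By \S\ref{sec:G2}, it is Borel Anosov in $\SL_7(\Rb)$.
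\end{proof}

\begin{remark}
The same subgroups are Borel Anosov in $\SO(4,3)$ and in $\SO(4,4)$. Indeed, the simple roots of these groups restrict to $\mu_1-\mu_2$, $\mu_2-\mu_3$ and $\mu_3$.

If $s\geq2$, we may perturb two of the cyclic generators so that they generate a Zariski-dense subgroup of $\SL_7(\Rb)$. The Anosov condition is open \cite{Lab,GW}, so Sambarino's question also has a negative answer among Zariski-dense subgroups.
\end{remark}

\section{Proof of Theorem \ref{thm:relative}}

For a full flag $z$ in $\Rb^d$, let $C_z$ be the set of flags transverse to $z$. It is homeomorphic to a Euclidean space.

The next lemma is a form of Dey's theorem that inversion preserves no component of the intersection of two opposite big cells \cite{Dey}. We give a short proof that also covers $d=5$. The same congruence appears in the crossing rule for symmetric matrices \cite{FRS}.

\begin{lemma}\label{lem:swap}
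Suppose that $d\not\equiv0,\pm1\pmod 8$. Then there is no path of transverse pairs in $C_z\times C_z$ from a pair $(x,y)$ to the pair $(y,x)$.
\end{lemma}
\begin{proof}
Let $f$ be the standard flag. The map $k\mapsto kf$ is a finite covering from $\Spin(d)$ to the flag manifold. Let $O\subset\Spin(d)$ be the preimage of $C_f$.

Each component of $O$ maps homeomorphically to $C_f$. It therefore contains exactly one element over the flag opposite to $f$, that is, exactly one lift of an antidiagonal matrix. Inversion preserves both $O$ and the set of such lifts.

Suppose that $(x_s,y_s)$ is a path as in the statement. Choose a continuous section $k\colon C_z\to\Spin(d)$ of the covering. Then $k(x_s)^{-1}k(y_s)$ is a path in $O$ from an element to its inverse. So inversion preserves a component of $O$, and the antidiagonal lift $\omega$ in that component satisfies $\omega^2=1$.

The image of $\omega$ in $\SO(d)$ is an antidiagonal involution. Its $(-1)$-eigenspace has even dimension $m$, with $m\in\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$. In the Clifford algebra, $\omega=\pm v_1\cdots v_m$ for an orthonormal basis $v_1,\dots,v_m$ of that eigenspace. Hence $\omega^2=(-1)^{m/2}$. So $4$ divides $m$, and $d\equiv0,\pm1\pmod8$, a contradiction.
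\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
{\bf We first show that every $P\in\Pc$ is virtually cyclic.} Suppose not. Let $p$ be the fixed point of $P$, and put $z=\xi(p)$. The group $\rho(P)$ fixes the full flag $z$, and its eigenvalues have modulus one. So it has a unipotent subgroup of finite index.

That subgroup is discrete, finitely generated, nilpotent, torsion-free and not cyclic. It therefore contains a lattice $L\cong\Zb^2$ in a unipotent group $A\cong\Rb^2$ that fixes $z$.

Let $x=\xi(p')$ with $p'\neq p$. Then $Ax\subset C_z$. Also $lx\to z$ as $l\to\infty$ in $L$, because $P$ is parabolic. Since $L$ is cocompact in $A$ and $A$ fixes $z$, it follows that $ax\to z$ as $a\to\infty$ in $A$. So $ax$ is transverse to $x$ for all $a$ outside a compact set.

Let $a_s$ run along a large half-circle in $A$ centred at the identity, from $a_0$ to $a_0^{-1}$. Then $(a_sx,a_s^{-1}x)$ is a path of transverse pairs in $C_z\times C_z$ that exchanges its two entries. This contradicts Lemma \ref{lem:swap}.

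{\bf We now examine the boundary.} By \cite[\S10]{Bow1} (see \cite[\S2.4]{TZ}), $\Gamma$ is the fundamental group of a finite graph of groups with finite edge groups, in which each vertex group is of one of two kinds. Either it is elementary, or it is non-elementary and relatively hyperbolic, with connected boundary embedded in $\partial(\Gamma,\Pc)$. If all vertex groups are elementary, then they are finite or virtually cyclic by the first step, and $\Gamma$ is virtually free.

Otherwise, let $M\subset\partial(\Gamma,\Pc)$ be the boundary of a non-elementary vertex group. Its peripheral subgroups are two-ended, so $M$ is locally connected \cite{Bow2}. A non-degenerate locally connected metric continuum is an arc or a circle, or else contains a tripod \cite[Ch.\ VIII]{Nad}.

Two points in a tripod can be exchanged without meeting, and a small tripod misses some point $p$ of the boundary. Applying $\xi$, we would contradict Lemma \ref{lem:swap} with $z=\xi(p)$. So $M$ contains no tripod. It is not an arc, because a non-elementary group cannot preserve the pair of endpoints. Hence $M$ is a circle.

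Two points on a circle can also be exchanged without meeting, so the same argument gives $M=\partial(\Gamma,\Pc)$. Thus $\Gamma$ is a finitely generated convergence group on the circle. By the theorem of Tukia and Gabai (see \cite[Thms.\ 2.1 and 2.2]{TZ}), it is virtually a free group or a surface group.
\end{proof}

\section{Questions}

Theorems \ref{thm:main} and \ref{thm:relative} decide Sambarino's question, and its relative version, for all $d$ except those with $d\geq8$ and $d\equiv0,\pm1\pmod 8$. In those dimensions the obstruction of Lemma \ref{lem:swap} disappears, but our construction does not apply directly. For instance, adding a trivial summand to our examples gives representations into $\SL_8(\Rb)$ that are $k$-Anosov for every $k$ except $k=4$.

\begin{question}
For every $d\geq 8$ with $d\equiv0,\pm1\pmod8$, is there a Borel Anosov subgroup of $\SL_d(\Rb)$ that is neither virtually free nor virtually a surface group?
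\end{question}

All of our new examples are free products, which leaves the following open.

\begin{question}
Is there a one-ended Borel Anosov subgroup of $\SL_7(\Rb)$ that is not virtually a surface group?
\end{question}

\end{document}
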